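\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\VC}{V_{\CC}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\textbf{\textsc{\Large The Lax conjecture and majorization for compact groups}}\\[2ex]
\textbf{\em\large La conjecture de Lax et la majorisation pour les groupes compacts}\\[3ex]
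\parbox[c]{12cm}{\footnotesize
{\sc R\'esum\'e.} Un groupe compact agit orthogonalement sur un espace euclidien $V$. Une courbe polynomiale de l'espace des orbites se rel\`eve en une courbe polynomiale de $V$ si et seulement si elle se rel\`eve au voisinage de chaque point non r\'eel. On en d\'eduit la conjecture de Lax pour tous les espaces sym\'etriques. Pour tout groupe compact, nous \'etablissons une in\'egalit\'e de Lidskii pour les applications hyperboliques.\\[3ex]
{\sc Abstract.} Let a compact group act orthogonally on a Euclidean space $V$. We prove that a polynomial curve in the orbit space lifts to a polynomial curve in $V$ if and only if it lifts near each nonreal point. This characterizes the representations for which the Lax conjecture holds in all degrees, and proves the conjecture for every symmetric space. For an arbitrary compact group we prove Lidskii's inequality for hyperbolic maps. Hence hyperbolicity preservers, linear or not, preserve majorization under a natural degree bound.}\\[5ex]
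\end{center}

\section{Introduction and main results}
Let $K$ be a compact group of orthogonal transformations of a Euclidean space $V$, and let $\sigma_1,\ldots,\sigma_m$ be homogeneous generators, of degrees $d_1,\ldots,d_m\ge1$, of the algebra of invariant polynomials. The fibers of $\sigma=(\sigma_1,\ldots,\sigma_m)$ are the orbits, so the closed set $\sigma(V)\subseteq\RR^m$ is the orbit space. We call a map $F:\RR^N\to\sigma(V)$ \emph{hyperbolic} if each $F_j$ is a form of degree $d_j$, and we write $\cZ(x)$ for the orbit $\sigma^{-1}(F(x))\subseteq V$.

If $K=O(n)$ acts on real symmetric matrices and the $\sigma_j$ are the coefficients of the characteristic polynomial, then hyperbolic maps are the same as hyperbolic polynomials $z^n+\sum_jF_j(x)z^{n-j}$. The Lax conjecture, proved in \cite{HV,LPR}, says that for $N=2$ every such map has the form $F(s,t)=\sigma(sA+tB)$. It carries eigenvalue inequalities over from matrices to hyperbolic polynomials \cite{Gu}, and Borcea and Br\"and\'en used it to show that linear hyperbolicity preservers preserve majorization \cite{BB}. Much later work has sought to raise $N$. The statement then fails even for powers of the polynomial \cite{Br}, and its version for cones holds for strictly hyperbolic polynomials \cite{KuN} but not in general \cite{OAI}. In this note we keep $N=2$ and settle the problem for an arbitrary group.

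Let $\VC=V\otimes\CC$. A \emph{holomorphic lift} of a map $c$ into $\CC^m$ is a holomorphic map $w$ into $\VC$ with $\sigma\circ w=c$. We say that $(K,V)$ has the \emph{Lax property} if every polynomial curve $f:\RR\to\sigma(V)$ equals $\sigma\circ v$ for a polynomial curve $v:\RR\to V$. Since $|v|^2$ is an invariant, $\deg f_j\le\ell d_j$ for all $j$ forces $\deg v\le\ell$. The case $\ell=1$ is thus the analog of the Lax conjecture.

\begin{theorem}\label{main}
Let $f:\RR\to\sigma(V)$ be a polynomial curve. The following are equivalent:
\begin{enumerate}
\item $f=\sigma\circ v$ for a polynomial curve $v:\RR\to V$;
\item $f$ has a holomorphic lift near every point of $\CC\setminus\RR$.
\end{enumerate}
Moreover, $(K,V)$ has the Lax property if and only if every holomorphic germ $(\CC,0)\to\sigma(\VC)$ has a holomorphic lift.
\end{theorem}

Condition (2) is automatic at all but finitely many points, but it can fail even for connected groups. Let $U(1)$ act on $\CC^2$ with weights $1$ and $2$, so that the invariants are $|a|^2$, $|b|^2$ and the real and imaginary parts of $a^2\bar b$. The invariants of $(\sqrt{1+t^2},1)$ are polynomials in $t$. A polynomial lift would have $b$ constant and $a^2=b(1+t^2)$, which is impossible.

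Recall that a representation is \emph{polar} if some linear subspace meets every orbit, and always orthogonally.

\begin{corollary}\label{lax}
The Lax property holds in each of the following cases:
\begin{enumerate}
\item $\fk\oplus\fp$ is the Cartan decomposition of a real reductive Lie algebra, and the connected group $K$ with Lie algebra $\fk$ acts on $V=\fp$;
\item the representation is polar and has connected orbits;
\item $U(n)$ acts by simultaneous conjugation on $r$-tuples of Hermitian matrices.
\end{enumerate}
It fails whenever some orbit is disconnected. In particular, a polar representation has the Lax property if and only if its orbits are connected.
\end{corollary}

In case (1) the orbit space is that of the restricted Weyl group. For example, eight binary forms of degrees $2,8,12,14,18,20,24,30$ with values in the orbit space of the Weyl group of $E_8$ are always the invariants of a linear pencil in the real half-spin representation of $\mathrm{Spin}(16)$.

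\begin{corollary}\label{horn}
Suppose that $(K,V)$ has the Lax property and that $F:\RR^N\to\sigma(V)$ is hyperbolic. For all $x,x'\in\RR^N$ there are $A\in\cZ(x)$ and $B\in\cZ(x')$ with $A+B\in\cZ(x+x')$.
\end{corollary}

Hyperbolic maps therefore satisfy the generalized Horn inequalities \cite{BK,KLM} of every Lie type. Taking for $F$ the invariants of a second symmetric space, we also recover the theorem of Kapovich, Leeb and Millson \cite{KLM} that the Horn cone depends only on the Weyl group.

Majorization survives when the Lax property fails. Following \cite{EP}, write $u\prec v$ if $u\in\conv(Kv)$. This is a relation between orbits, and it is the usual majorization order when $K=S_n$ acts on $\RR^n$.

\begin{theorem}\label{lid}
Let $K$ be any compact group, let $F:\RR^N\to\sigma(V)$ be hyperbolic, and let $x,x'\in\RR^N$. There is a real analytic curve $v:\RR\to V$ such that $v(t)\in\cZ(x+tx')$ and $v'(t)\prec\cZ(x')$ for all $t$. In particular,
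\begin{equation}\label{eq-lid}
\cZ(x+x')\subseteq\cZ(x)+\conv\cZ(x').
\end{equation}
\end{theorem}

\begin{corollary}\label{pres}
Let $L$ be a compact group acting linearly on $\RR^N$, and let $F:\RR^N\to\sigma(V)$ be an $L$-invariant polynomial map with $\deg F_j\le d_j$ for all $j$. If $x\prec x'$ with respect to $L$, then $\sigma^{-1}(F(x))\prec\sigma^{-1}(F(x'))$ with respect to $K$.
\end{corollary}

For symmetric groups, and $F$ given by a linear operator on polynomials, Corollary \ref{pres} is the main implication of \cite[Theorem 1]{BB}. The degree bound is then supplied by \cite[Lemma 3 and Remark 1]{BB}.

Several special cases of these results are known. For real symmetric matrices, Corollary \ref{lax} is the Helton--Vinnikov theorem in the form given by Hanselka \cite{Ha}, and for real rectangular matrices it can be assembled from \cite{Ha,HS}. For $K=S_n$, the inclusion \eqref{eq-lid} is the Lidskii inequality of \cite{Gu,DS}, which refines the convexity theorems of \cite{Ga,BGLS}; see \cite{LR} for its use with preservers. Smooth and analytic lifts over invariants were studied in \cite{AKLM,PR}, and lifts for finite groups in \cite{KLMR}. We know of no earlier version of Theorems \ref{main} and \ref{lid} for general groups, or of the Lax conjecture for the exceptional root systems. We do not give a list of the nonpolar representations with the Lax property.

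The proofs rest on matrix spectral factorization. This tool was applied to the Hermitian form of the Lax conjecture in \cite{GKVW}. The idea of lowering a norm by a holomorphic change of gauge appears in \cite{BFT,Do}. Our proofs do not use the Helton--Vinnikov theorem.

\section{Proof of Theorem \ref{main}}
Extend the inner product of $V$ to a bilinear form $\langle\cdot,\cdot\rangle$ on $\VC$, and let $\|\cdot\|$ be the Hermitian norm. Let $G=K\exp(i\fk)\subseteq GL(\VC)$ be the complexification of $K$, where $\fk$ is the Lie algebra of $K$. It is closed under adjoints and preserves $\sigma$. Put $X=\sigma(\VC)$, and for $c\in X$ let
$$
\mu(c)=\min\{\|w\|:\sigma(w)=c\}.
$$
A vector $w$ is \emph{minimal} if $\|w\|=\mu(\sigma(w))$. We write $\DD$ for the unit disc and $\HH$ for the upper half-plane. We need two classical results.

\begin{theorem}[\cite{KN,Lu,Sch}]\label{git}
\leavevmode
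\begin{enumerate}
\item The set $X$ is Zariski closed. Each fiber of $\sigma:\VC\to X$ contains exactly one closed $G$-orbit, and this orbit lies in the closure of every orbit in the fiber.
\item The minimal vectors in a fiber form one $K$-orbit, contained in the closed $G$-orbit. The function $\mu$ is continuous.
\item The set $X$ is a finite disjoint union of locally closed subvarieties, called strata. Over each stratum, the union of the closed orbits is Zariski closed in the preimage of the stratum, and $\sigma$ makes it a locally trivial holomorphic fiber bundle.
\end{enumerate}
\end{theorem}

\begin{remark}\label{real}
The invariant $\langle w,w\rangle$ is constant on fibers, and $\|w\|^2\ge|\langle w,w\rangle|$. Hence $av$ is minimal for all $a\in\CC$ and $v\in V$. By Theorem \ref{git}(2), all minimal vectors over $\sigma(av)$ lie in $aV$.
\end{remark}

\begin{theorem}[\cite{WM,Do}]\label{wm}
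Let $\Omega$ be a disc or an annulus, and let $W$ be a smooth positive definite matrix function on $\partial\Omega$. There is an invertible matrix function $\Psi$ on the universal cover of $\overline\Omega$, continuous there and holomorphic in the interior, such that $\Psi^*\Psi=W$ on the boundary. Each deck transformation multiplies $\Psi$ on the left by a constant unitary matrix.
\end{theorem}

The main step is to make a holomorphic lift minimal along the boundary.

\begin{lemma}\label{almost}
Let $\Omega$ be a disc or an annulus, let $\phi$ be a $\VC$-valued holomorphic map near $\overline\Omega$, and let $\epsilon>0$. On the universal cover of $\Omega$ there is a holomorphic lift $\psi$ of $c=\sigma\circ\phi$, continuous up to the boundary, with
$$
\|\psi\|\le\mu(c)+\epsilon\quad\text{on the boundary.}
$$
Each deck transformation multiplies $\psi$ by an orthogonal transformation of $V$ that preserves $\sigma$.
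\end{lemma}

\begin{proof}
By Theorem \ref{git}, each point of $\partial\Omega$ lies on an open arc on which
\begin{equation}\label{eq-eps}
\|g\phi(z)\|<\mu(c(z))+\epsilon
\end{equation}
for some constant $g\in G$. Cover each boundary circle by finitely many such arcs, with only consecutive arcs overlapping. Let $g_1,g_2$ belong to consecutive arcs, and write $g_2g_1^{-1}=k\exp(H)$ with $k\in K$ and $H\in i\fk$. The operator $H$ is Hermitian, so $s\mapsto\|\exp(sH)w\|^2$ is convex for every $w$. Thus on the overlap \eqref{eq-eps} holds for $g=\exp(sH)g_1$ whenever $0\le s\le1$. Let $s$ pass smoothly from $0$ to $1$ inside each overlap, and put $W=g^*g$. This defines a smooth positive definite function $W:\partial\Omega\to G$.

Let $\Psi$ be given by Theorem \ref{wm}. After multiplying it by a constant unitary matrix, we may assume that $\Psi$ takes a value in $G$ at one boundary point. On the boundary $\sigma\circ W=\sigma$, so for every $w\in\VC$,
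$$
\sigma(\Psi^*w)=\sigma(\Psi^{-1}w).
$$
Both sides are bounded harmonic functions on the universal cover, which is a disc or a strip, so they agree everywhere. The left side is antiholomorphic and the right side is holomorphic. Hence both are constant, and by the normalization $\sigma\circ\Psi(z)=\sigma$ for all $z$.

It follows that $\psi=\Psi\phi$ is a lift of $c$, and on the boundary $\|\psi\|=\|g\phi\|$. The monodromy of $\Psi$ is unitary and preserves $\sigma$. It therefore preserves $\langle\cdot,\cdot\rangle$, and so it preserves $V$.
\end{proof}

\begin{lemma}\label{minimal}
Suppose that a bounded holomorphic map $c:\DD\to X$ has a holomorphic lift. Then it has a bounded holomorphic lift whose boundary values are minimal almost everywhere.
\end{lemma}

\begin{proof}
For $r<1$, Lemma \ref{almost} gives a lift $\psi_r$ of $c(rz)$ with $\|\psi_r(z)\|\le\mu(c(rz))+1-r$ for $|z|=1$. These lifts are uniformly bounded. Along a sequence $r\to1$ they converge, locally uniformly in $\DD$, to a bounded lift $\psi$ of $c$. By Parseval's identity, Fatou's lemma and dominated convergence, the boundary values satisfy
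$$
\int_{|z|=1}\|\psi\|^2\,|dz|\le\liminf\int_{|z|=1}\|\psi_r\|^2\,|dz|\le\int_{|z|=1}\mu(c)^2\,|dz|.
$$
On the other hand $\sigma(\psi)=c$, and hence $\|\psi\|\ge\mu(c)$, almost everywhere on the circle. So equality holds almost everywhere.
\end{proof}

The next lemma turns smooth lifts into holomorphic ones.

\begin{lemma}\label{dbar}
Let $\Omega\subseteq\CC$ be a domain, let $S\subset\Omega$ be finite, and let $c:\Omega\to X$ be holomorphic with $c(\Omega\setminus S)$ contained in one stratum. Suppose that $u:\Omega\to\VC$ is smooth, that $\sigma\circ u=c$, that $u$ is holomorphic near $S$, and that $Gu(z)$ is closed for all $z\notin S$. Then $c$ has a holomorphic lift on $\Omega$.
\end{lemma}

\begin{proof}
Off $S$, the map $u$ is a section of a holomorphic fiber bundle whose fibers are orbits. So $\partial u/\partial\bar z$ is tangent to $Gu(z)$, and
$$
\frac{\partial u}{\partial\bar z}+a(z)u(z)=0
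$$
for some $a(z)$ in the Lie algebra of $G$. Take the solution $a(z)$ of least norm. It is smooth off $S$, since the orbits have constant dimension, and it vanishes near $S$.

In one complex dimension, $\bar\partial+a\,d\bar z$ defines a holomorphic structure on the trivial principal $G$-bundle \cite{KM}. A topologically trivial holomorphic principal bundle over a Stein manifold is holomorphically trivial \cite{Gr}. Hence there is a smooth $b:\Omega\to G$ with $\partial b/\partial\bar z=ba$, and $bu$ is a holomorphic lift of $c$.
\end{proof}

Clearly (1) implies (2) in Theorem \ref{main}. Assume (2). Since $X$ is Zariski closed, $f(\CC)\subseteq X$, and there is a finite set $S$ such that $f(\CC\setminus S)$ lies in one stratum. By Theorem \ref{git}(3),
$$
Y=\{(z,w): z\in\CC\setminus S,\ \sigma(w)=f(z),\ Gw\text{ is closed}\}
$$
is a fiber bundle over $\CC\setminus S$, and it is cut out of $(\CC\setminus S)\times\VC$ by polynomials. In particular (2) is automatic off $S$.

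We first construct a lift on all of $\HH$. Choose small disjoint discs $D_1,\ldots,D_k$ around the points of $S\cap\HH$, with a holomorphic lift on each. By Lemma \ref{minimal} we may take the lift $\psi_j$ on $D_j$ to be bounded, with minimal boundary values almost everywhere. Then $(z,\psi_j(z))\in Y$ for almost all $z\in\partial D_j$. The polynomials defining $Y$ therefore vanish identically on the graph of $\psi_j$. After shrinking the discs, $\psi_j$ is thus a section of $Y$ on a punctured neighborhood of $\overline{D_j}$.

Join each $D_j$ to $D_{j+1}$ by an arc, keeping the arcs disjoint. The group $G$ is transitive on the fibers of $Y$. So, after multiplying $\psi_2,\psi_3,\ldots$ in turn by constant elements of $G$, we can join these sections by sections over the arcs. The complement of the discs in $\HH$ deformation retracts onto the union of the circles and the arcs, and hence the section extends to $\HH\setminus S$. (If $k=0$, a section exists because $\HH$ is contractible.) We may smooth it without changing it near $S$. Lemma \ref{dbar} now gives a holomorphic lift of $f$ on $\HH$.

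Next choose an integer $\ell$ with $\deg f_j\le\ell d_j$ for all $j$, and identify $\HH$ with $\DD$ by $z=(1+it)/(1-it)$. The map $c$ with components
$$
c_j(z)=(1-it)^{-\ell d_j}f_j(t)
$$
is bounded on $\DD$, and it has a holomorphic lift since $\sigma_j$ is homogeneous of degree $d_j$. Let $\psi(z)=\sum_{k\ge0}a_kz^k$ be the lift from Lemma \ref{minimal}. By Remark \ref{real}, $(1-it)^\ell\psi(z)\in V$ for almost all real $t$. This says that $\bar\psi=z^{-\ell}\psi$ almost everywhere on the circle. Comparing Fourier coefficients, we get $a_k=0$ for $k>\ell$ and $\bar a_k=a_{\ell-k}$ for $0\le k\le\ell$. Thus
$$
v(t)=(1-it)^\ell\psi(z)=\sum_{k=0}^\ell a_k(1+it)^k(1-it)^{\ell-k}
$$
is a polynomial curve in $V$ with $\sigma\circ v=f$. This proves (1).

It remains to prove the last sentence of the theorem. If all germs lift, then the Lax property follows from what we have just shown. For the converse we need a supply of polynomial curves.

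\begin{lemma}\label{twist}
Suppose that $(K,V)$ has the Lax property.
\begin{enumerate}
\item Let $k\in O(V)$ preserve $\sigma$, and let $M$ be a positive integer. Let $u:\RR\to V$ be a finite sum of terms $a_\alpha e^{i\alpha\theta}$ with $\alpha\in[-M,M]$, such that $u(\theta+2\pi)=ku(\theta)$. Then $\sigma\circ u=\sigma\circ w$ for a trigonometric polynomial $w:\RR\to V$ of degree at most $M$.
\item All orbits of $K$ in $V$ are connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The exponential sum $\sigma_j(u(\theta))$ has period $2\pi$, so it is a trigonometric polynomial of degree at most $Md_j$. With $t=\tan(\theta/2)$, it follows that $\sigma((1+t^2)^Mu)$ is a polynomial curve in $t$ with components of degree at most $2Md_j$. Take a polynomial lift, which has degree at most $2M$, and divide it by $(1+t^2)^M$.

(2) Let $k\in K$ and $v\in V$. Write $v=\sum v_\alpha$, where $v_\alpha\in\VC$, $kv_\alpha=e^{2\pi i\alpha}v_\alpha$ and $0\le\alpha<1$. Apply (1) to $u(\theta)=\re\sum e^{i\alpha\theta}v_\alpha$. Let $K^0$ be the identity component of $K$. It has finite index, so for some $k'\in K$ we have $k'w(\theta)\in K^0u(\theta)$ for uncountably many $\theta$. The invariants of $K^0$ separate its orbits, so by analyticity this holds for all $\theta$. Since $w(2\pi)=w(0)$, we get $kv=u(2\pi)\in K^0u(0)=K^0v$.
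\end{proof}

Assume the Lax property, and let $c$ be a holomorphic germ in $X$. By Lemma \ref{twist}(2) we may replace $K$ by $K^0$, so that $G$ is connected. After rescaling, $c$ is holomorphic for $|z|<2$ and lies in one stratum for $0<|z|<2$. The bundle of closed orbits over this punctured disc has connected fibers, so it has a smooth section. By Lemma \ref{dbar}, $c$ has a holomorphic lift there.

Apply Lemma \ref{almost}, with $\epsilon=1$, on the annuli $r<|z|<1$. By the maximum principle the resulting lifts are bounded uniformly in $r$. Letting $r\to0$ along a suitable sequence, we obtain a bounded multivalued lift $\psi$ on $0<|z|<1$, whose monodromy $k\in O(V)$ preserves $\sigma$. Decomposing $\psi$ along the eigenspaces of $k$ and using boundedness, we find
$$
\psi(z)=\sum_{\alpha\ge0}a_\alpha z^\alpha,\qquad ka_\alpha=e^{2\pi i\alpha}a_\alpha,
$$
where $\alpha$ runs over finitely many classes modulo $\mathbb{Z}$. Fix a positive integer $M$ and put
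$$
u=\sum_{\alpha<M}\big(a_\alpha z^{\alpha-M}+\bar a_\alpha z^{M-\alpha}\big).
$$
For $z=e^{i\theta}$ this is a curve as in Lemma \ref{twist}(1). Let $w$ be the trigonometric polynomial given by that lemma. Then $z^Mw$ is a polynomial in $z$, and by analytic continuation
$$
\sigma(z^Mw)=\sigma(z^Mu)=\sigma\big(\psi+O(|z|^M)\big)=c+O(|z|^M)\qquad(z\to0).
$$
So the system $\sigma(\,\cdot\,)=c$ is solvable modulo every power of $z$. By Greenberg's theorem \cite{Gb} for the ring of convergent power series, it has an exact solution. This completes the proof of Theorem \ref{main}.

\section{Proofs of Corollaries \ref{lax} and \ref{horn}}
In case (1) of Corollary \ref{lax}, choose the $\sigma_j$ algebraically independent. By a theorem of Kostant and Rallis \cite[Chapter II]{KR}, $\fp\otimes\CC$ contains an affine subspace that $\sigma$ maps isomorphically onto $\CC^m$. Every holomorphic germ therefore lifts, and Theorem \ref{main} applies.

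\begin{remark}
Here the lift on $\HH$ is available from the start, so Lemma \ref{dbar} is not needed. The original Lax conjecture thus follows from the Kostant--Rallis section, Lemma \ref{minimal} and the comparison of Fourier coefficients above.
\end{remark}

In case (2), $K$ and $K^0$ have the same orbits. By Dadok's theorem \cite{Da}, these are the orbits of a representation as in (1). Representations with the same orbits have the same invariants, so (2) follows from (1).

In case (3), $\VC=M_n(\CC)^r$ with the conjugation action of $GL_n$. The invariants are generated by traces of words, and the closed orbits are those of semisimple tuples \cite{Pro}. Regard a polynomial curve $f$ as a point of $X$ over the field $\CC(z)$. The closed orbit above this point is a homogeneous space of the connected group $GL_n$, defined over $\CC(z)$. This field has dimension at most one, so the orbit has a rational point $B=(B_1,\ldots,B_r)$ by Springer's theorem \cite[III.2.4]{Se}.

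Let $R$ be the unital $\CC[z]$-algebra generated by the $B_i$. Its $\CC(z)$-span is a semisimple algebra, on which the form $\tr(PQ)$ is nondegenerate. On $R$ this form takes values in $\CC[z]$. So $R$ is contained in the dual lattice of any basis of the span chosen from $R$, and it is a finitely generated $\CC[z]$-module. Then $R\cdot\CC[z]^n$ is a free module of rank $n$ stable under each $B_i$. In a basis of this module $B$ has polynomial entries, which gives a holomorphic lift of $f$ on $\CC$. Theorem \ref{main} applies.

The statement about disconnected orbits is Lemma \ref{twist}(2), so Corollary \ref{lax} is proved.

For Corollary \ref{horn}, the curve $F(x+tx')$ has components of degree at most $d_j$, and so it equals $\sigma(A+tB)$ for some $A,B\in V$. Take $t=0$ and $t=1$, and compare the coefficients of $t^{d_j}$.

\section{Proofs of Theorem \ref{lid} and Corollary \ref{pres}}
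Let $f(t)=F(x+tx')$, and let $S$ and $Y$ be as in Section 2. We avoid the local obstructions by passing to a universal covering map $p:\DD\to\HH\setminus S$. The pullback of $Y$ to $\DD$ has a smooth section, so $f\circ p$ has a holomorphic lift by Lemma \ref{dbar}. Apply Lemma \ref{minimal} to the bounded map with components $(1-ip)^{-d_j}f_j\circ p$, and multiply the resulting lift by $1-ip$. We obtain a multivalued holomorphic lift $w$ of $f$ on $\HH\setminus S$, all of whose branches satisfy
\begin{equation}\label{eq-growth}
\|w(t)\|\le C|t+i|
\end{equation}
with one constant $C$.

Consider a half-disc in $\HH\setminus S$ with its diameter on $\RR$. Each branch of $p^{-1}$ on it tends to the unit circle along the diameter, and so extends conformally across the diameter by reflection. Hence every branch of $w$ has minimal boundary values almost everywhere on $\RR$, and these lie in $V$ by Remark \ref{real}. Therefore every branch of $w$ extends by reflection across $\RR$. By \eqref{eq-growth} and Cauchy's estimates,
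\begin{equation}\label{eq-finite}
\|\im w(t)\|=O(\im t)\quad\text{near each point of }\RR,
\end{equation}
uniformly over the branches.

In the same way, for $R$ large, each branch of $w(t)/t$ on $\{t\in\HH:|t|>R\}$ extends to a bounded holomorphic function on $|t|>R$. Thus
\begin{equation}\label{eq-infty}
w(t)=tB+A+O(1/|t|)\qquad(t\to\infty),
\end{equation}
where $A,B\in V$ depend on the branch and the error term is uniform. Since $\sigma(w(t)/t)\to F(x')$, we have $B\in\cZ(x')$.

For $y\in V$ put
$$
h_y(x')=\max\{\langle y,B\rangle:B\in\cZ(x')\},\qquad
U(t)=\sup_{\text{branches}}\im\langle y,w(t)\rangle-h_y(x')\im t.
$$
On $\HH\setminus S$, the function $U$ is locally the supremum of a bounded family of harmonic functions, so it is continuous and subharmonic. It is bounded above near $S$ by \eqref{eq-growth}. By \eqref{eq-finite} and \eqref{eq-infty}, $\limsup U\le0$ at every point of $\RR\cup\{\infty\}$. Since $S$ is finite, the maximum principle gives $U\le0$.

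Choose a branch of $w$ on a strip $0<\im t<\delta$ free of $S$, and let $v:\RR\to V$ be its boundary value. Then $v$ is real analytic and $v(t)\in\cZ(x+tx')$. Moreover,
$$
\langle y,v'(t)\rangle=\lim_{\epsilon\downarrow0}\frac{\im\langle y,w(t+i\epsilon)\rangle}{\epsilon}\le h_y(x')\qquad\text{for all }y\in V.
$$
Hence $v'(t)\in\conv\cZ(x')$. Integrating over $[0,1]$ and applying $K$ gives \eqref{eq-lid}, which proves Theorem \ref{lid}.

Finally, let $F$ be as in Corollary \ref{pres}. The forms $x_0^{d_j}F_j(x/x_0)$ define a hyperbolic map on $\RR^{N+1}$, because $\sigma(V)$ is closed and $\sigma_j$ is homogeneous of degree $d_j$. For this map the function $h_y$ is positively homogeneous, and it is subadditive by \eqref{eq-lid}. So it is convex. Restricting to $x_0=1$, we see that
$$
x\mapsto\max\{\langle y,v\rangle:\sigma(v)=F(x),\ v\in V\}
$$
is convex and $L$-invariant. If $x\in\conv(Lx')$, its value at $x$ is therefore at most its value at $x'$. As this holds for every $y\in V$, the orbit $\sigma^{-1}(F(x))$ lies in the convex hull of $\sigma^{-1}(F(x'))$.

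\end{document}
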